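\documentclass[11pt]{article}

\usepackage{amsfonts,amssymb,amsmath,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{remark}[theorem]{Remark}

\DeclareMathOperator{\Ai}{Ai}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\artanh}{artanh}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\K}{\mathbb K}
\newcommand{\A}{\mathbf A}

\numberwithin{equation}{section}

\begin{document}

\title{The $5/3$ cusp in the random matrix model \\ with external source}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The eigenvalue density of a Hermitian random matrix with external source can have a cusp with exponent $5/3$. For the quartic potential this happens where the Pearcey and Painlev\'e II transitions meet. We find the local eigenvalue statistics at this cusp, and we prove that they are universal for even real analytic potentials in the one-interval case.

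The limit is a two-parameter family of determinantal point processes on the scale $n^{-3/8}$. In analogy with Kuijlaars' solution of the tacnode Riemann-Hilbert problem, we express the correlation kernel through integrals of resolvent functions along rotated rays.
\end{abstract}

\section{Introduction}

The random matrix model with external source is a unitary ensemble whose symmetry is broken by a fixed Hermitian matrix. If the potential is Gaussian and the source has two eigenvalues $\pm a$, then a gap in the spectrum closes at a critical value of $a$. The density has a cusp $|x|^{1/3}$ at that moment, and the local statistics are given by the Pearcey kernel \cite{BK3,BH,TW}. The same kernel governs the cusps of Wigner-type matrices \cite{EKS}.

Non-Gaussian potentials were studied by Bleher, Delvaux, and Kuijlaars \cite{BDK} and by Aptekarev, Lysov, and Tulyakov \cite{ALT}. The phase diagram in \cite{BDK} for the quartic potential has a curve of Pearcey transitions and a curve of Painlev\'e II transitions, and the two curves meet in a multicritical point. Mart\'inez-Finkelshtein and Silva \cite{MFS} later classified the singularities allowed by the spectral curves of the model, for polynomial potentials and a source with two eigenvalues. Apart from the types known from unitary ensembles, they found exactly two: the Pearcey cusp $|x|^{1/3}$ and a cusp $|x|^{5/3}$. The multicritical point is of the second type. To our knowledge the local statistics at a $5/3$ cusp have remained open, even for the quartic potential.

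In this paper we determine them for the symmetric model. The difficulty is a local Riemann-Hilbert (RH) problem for three functions, for which no solution in classical special functions is available. We write its solution in a form modeled on the one that Kuijlaars \cite{Kui} used for the tacnode RH problem, building on Delvaux \cite{Del} and on Baik, Liechty, and Schehr \cite{BLS}. An elementary function is corrected by an integral against a resolvent function, and the integration rays are related by rotations over multiples of $2\pi/3$. For the tacnode the resolvent is that of the Airy operator. Here we have to find the operator and prove that its resolvent exists. Other RH problems of higher rank at critical points were analyzed recently for the Ising model on random graphs \cite{DHL} and for Muttalib-Borodin ensembles \cite{WX}. Those results do not cover the present model.

Several other tools come from earlier work. The reduction to a scalar problem on a uniformizing plane goes back to \cite{CR,CW}, see also \cite{Wang}. The opening of lenses and the uniqueness argument at the soft edge are as in \cite{DKMVZ}, and modified phase functions were used for double scaling limits in \cite{BK3,CK}. Our local problem has the structure of two touching Angelesco intervals, as in \cite{DeK}, with a phase of higher degree. Our vanishing lemma adapts the classical count of sign changes of multiple orthogonal polynomials. Instead of matching parametrices we use a blow-up argument of the kind that is familiar from elliptic equations.

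The main results are Theorems \ref{theo:solution} and \ref{theo:limit} in section \ref{sec:statement}. They are proved in section \ref{sec:proofs}. Section \ref{sec:kernel} contains properties of the new kernel, and the calculations with the phase function are collected in section \ref{sec:appendix}. We do not treat cusps without reflection symmetry, or spectra with several intervals.

\section{Statement of results} \label{sec:statement}

\subsection{The external source model}

Let $V$ be even and real analytic on $\R$, with $V(x)/|x| \to +\infty$ as $|x| \to \infty$. For $n = 2k$ and real $N, a_N > 0$ we consider the probability measure
\begin{equation} \label{model}
 \frac{1}{Z}\, e^{-N \Tr (V(M) - EM)}\, dM
\end{equation}
on $n \times n$ Hermitian matrices, where $E$ has eigenvalues $a_N$ and $-a_N$, each with multiplicity $k$.

We use the following fact from \cite{BK1,ZJ}. Let $\mathcal Q$ be the span of the functions $x^j e^{\pm N a_N x}$, $0 \le j < k$. There is a unique $\mathcal K_n(x,y)$ that is a polynomial of degree $< n$ in $x$, belongs to $\mathcal Q$ as a function of $y$, and satisfies
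\begin{equation} \label{reproducing}
 \int_\R \mathcal K_n(x,y)\, q(x)\, e^{-NV(x)}\, dx = q(y), \qquad q \in \mathcal Q.
\end{equation}
The eigenvalues of $M$ are a determinantal point process with correlation kernel $K_n(x,y) = e^{-NV(x)} \mathcal K_n(x,y)$.

We will let $n/N \to 1$ and $a_N \to a > 0$, where $V$ and $a$ are as follows.

\begin{assumption} \label{ass}
There is an even probability measure $\mu$ on an interval $[-b,b]$ with a continuous density $\psi$ that is positive for $0 < |x| < b$, such that
\[ \psi(x) \sim d\, |x|^{5/3} \quad (x \to 0), \qquad \psi(x) \sim d'\, (b-x)^{1/2} \quad (x \to b-) \]
with $d, d' > 0$, and such that for some constant $\ell$,
\begin{equation} \label{EL}
 \int_{-b}^b \log|x-y|\, d\mu(y) + \int_0^b \log|x-y|\, d\mu(y) - V(x) + ax
 \begin{cases} = \ell, & 0 \le x \le b, \\ < \ell, & x > b. \end{cases}
\end{equation}
\end{assumption}

These are the variational conditions of the vector equilibrium problem of \cite{BDK} when its upper constraint is not active and its second measure is eliminated by balayage. The multicritical point of the quartic model is an example.

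\begin{proposition} \label{prop:quartic}
Assumption \ref{ass} holds for $V(x) = \frac14 x^4 - \frac{\sqrt3}{2} x^2$ and $a = 3^{-3/4}$, with $b = \frac12 3^{5/4}$ and $d = \frac{1}{2\pi} 3^{1/6}$.
\end{proposition}

\subsection{The cusp RH problem} \label{subsec:RH}

The problem depends on $\nu \in \{-\frac12, \frac12\}$ and on two real parameters $\tau_1, \tau_2$. We put
\begin{equation} \label{g}
 \omega = e^{2\pi i/3}, \qquad \beta = 1 - 2\nu \in \{2, 0\}, \qquad g(\zeta) = \zeta^4 + \tau_2 \zeta^2 + \tau_1 \zeta.
\end{equation}
All fractional powers are principal.

Let $\sigma, Y \in \C$. We call $(u, \tilde u, v)$ an \emph{admissible triple with pole} $\sigma/(X-Y)$ if $u$ and $\tilde u$ are entire, $v$ is analytic in $\C \setminus (\R \cup \{Y\})$, and for every $\rho > |Y|$ the function
\begin{equation} \label{admissible}
 v(X) - \int_0^\rho \frac{u(r)\, r^\nu}{r-X}\, dr - \int_{-\rho}^0 \frac{\tilde u(r)\, |r|^\nu}{r-X}\, dr - \frac{\sigma}{X-Y}
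\end{equation}
extends analytically to $|X| < \rho$. In particular the boundary values $v_\pm$ from above and below satisfy
\begin{equation} \label{vjump}
 v_+ - v_- = 2\pi i\, X^\nu u \quad \text{on } (0,\infty), \qquad v_+ - v_- = 2\pi i\, |X|^\nu \tilde u \quad \text{on } (-\infty,0).
\end{equation}
Consider the sectors
\[ S_0 : |\arg(-\zeta)| < \tfrac\pi3, \qquad S_1^\pm : \tfrac\pi3 < \pm \arg \zeta < \tfrac{2\pi}3, \qquad S_2 : |\arg \zeta| < \tfrac\pi3. \]
The \emph{cusp RH problem} asks for an admissible triple such that, uniformly as $\zeta \to \infty$,
\begin{equation} \label{asymptotic}
\begin{aligned}
 u(\zeta^3) & = O(\zeta^{-\nu-2} e^{-g(\zeta)}) && \text{in } S_0, \\
 v(\zeta^3) & = O(\zeta^{-\beta-1} e^{-g(\zeta)}) && \text{in } S_1^\pm, \\
 \tilde u(\zeta^3) & = O(\zeta^{-\nu-2} e^{-g(\zeta)}) && \text{in } S_2.
\end{aligned}
\end{equation}

It is convenient to combine the three functions into one. Let $\Omega_1^\pm$ be the sector $S_1^\pm$ widened by the angle $\eta = \pi/6$ on both sides, and let $\Omega_0 \subset S_0$ and $\Omega_2 \subset S_2$ be the two remaining sectors. By \eqref{vjump}, $v(\zeta^3)$ has a meromorphic continuation $\hat v(\zeta)$ from $S_1^\pm$ to $\Omega_1^\pm$. The function \emph{attached} to the triple is
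\begin{equation} \label{attached}
 f(\zeta) = e^{g(\zeta)} \times \begin{cases}
 4\pi\nu\, (-\zeta)^{1+\nu}\, u(\zeta^3), & \zeta \in \Omega_0, \\
 \zeta^\beta\, \hat v(\zeta), & \zeta \in \Omega_1^\pm, \\
 -4\pi\nu\, \zeta^{1+\nu}\, \tilde u(\zeta^3), & \zeta \in \Omega_2. \end{cases}
\end{equation}
For $\zeta \in \Omega_1^\pm \setminus S_1^\pm$, let $\zeta^*$ be the point in the closure of $S_1^\mp$ with the same cube. Then \eqref{vjump} is equivalent to
\begin{equation} \label{difference}
 \zeta^\beta \big( \hat v(\zeta) - \hat v(\zeta^*) \big) = \begin{cases}
 4\pi\nu\, (-\zeta)^{1+\nu}\, u(\zeta^3), & \zeta \in \overline{S_0}, \\
 -4\pi\nu\, \zeta^{1+\nu}\, \tilde u(\zeta^3), & \zeta \in \overline{S_2}. \end{cases}
\end{equation}
The four rays that separate the sectors in \eqref{attached} are obtained by rotating the two halves of the imaginary axis by $\omega$ and $\omega^2$. We orient them away from $0$, with the $+$ side on the left. By \eqref{difference},
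\begin{equation} \label{fjump}
 (f_+ - f_-)(i\omega^j s) = (-1)^{j-1} \omega^{j\beta}\, e^{g(i\omega^j s) - g(is)}\, f(is), \qquad s \in \R \setminus \{0\}, \ j = 1,2.
\end{equation}
The exponential has modulus $\exp(-\frac32 s^4 + O(s^2))$ as $s \to \pm\infty$.

We have $\re g(\zeta) \le \re g(\zeta^*)$ for large $\zeta \in \Omega_1^\pm \setminus S_1^\pm$. Hence, by \eqref{difference}, the conditions \eqref{asymptotic} are equivalent to $f(\zeta) = O(1/\zeta)$. This equivalence holds for every choice of $\eta \in (0, \pi/4)$.

\subsection{Resolvent functions}

For $s \in \R$ and $\zeta$ not on the four rays, define
\begin{equation} \label{A}
 A(\zeta, s) = \frac{\sgn s}{2\pi} \sum_{j=1}^2 (-1)^{j-1} \omega^{j(\beta+1)}\, \frac{e^{g(i\omega^j s) - g(is)}}{i\omega^j s - \zeta},
\end{equation}
and let $\A$ be the integral operator on $L^2(\R)$ with kernel $A(is', s)$.

\begin{proposition} \label{prop:invertible}
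For all real $\tau_1, \tau_2$ and $\nu = \pm\frac12$, the operator $\A$ is bounded and $I - \A$ is invertible.
\end{proposition}

Let $\varphi$ be a rational function without poles on the imaginary axis. Then $\A$ maps the function $\varphi(i\,\cdot)$ into $L^2(\R)$, and we define
\begin{align}
 Q_\varphi & = \varphi(i\,\cdot) + (I-\A)^{-1} \A\, \varphi(i\,\cdot), \label{Q} \\
 (\mathcal T \varphi)(\zeta) & = \varphi(\zeta) + \int_\R A(\zeta,s)\, Q_\varphi(s)\, ds. \label{T}
\end{align}
For $\varphi(\zeta) = 1/(\zeta - \xi)$ we write $\mathcal T \varphi(\zeta) = R_\nu(\zeta, \xi)$.

\subsection{The solution of the cusp RH problem}

\begin{theorem} \label{theo:solution}
\begin{enumerate}
\item[\rm (a)] For every polynomial $\varphi$ there is exactly one admissible triple with $\sigma = 0$ whose attached function is $\varphi(\zeta) + O(1/\zeta)$ at infinity. Its attached function is $\mathcal T \varphi$.
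\item[\rm (b)] For $\sigma = 1$ and $Y > 0$ the cusp RH problem has exactly one solution. Its attached function is $\mathcal T \varphi_Y$, where
\begin{equation} \label{phiY}
 \varphi_Y(\zeta) = \frac13 \sum_{l=1}^2 \frac{\xi_l^{\beta-2} e^{g(\xi_l)}}{\zeta - \xi_l}, \qquad \xi_l = \omega^l\, Y^{1/3}.
\end{equation}
\end{enumerate}
\end{theorem}

We denote the first component $u(X)$ of the solution in part (b) by $\K_\nu(X,Y)$. For $X > 0$ put $\zeta_j = \omega^j X^{1/3}$. Then $v_-(X) = \hat v(\zeta_1)$ and $v_+(X) = \hat v(\zeta_2)$, so that \eqref{vjump} gives
\begin{equation} \label{Knu}
 \K_\nu(X,Y) = \frac{X^{-\nu}}{6\pi i} \sum_{j,l=1}^2 (-1)^j\, \zeta_j^{-\beta}\, \xi_l^{\beta-2}\, e^{g(\xi_l) - g(\zeta_j)}\, R_\nu(\zeta_j, \xi_l).
\end{equation}

\begin{remark}
The recessive solutions of the tacnode problem in \cite{Kui} have components of the form $F(z) + \int F(z + C(x-t)) R_t(x,t)\, dx$. There $F$ is an Airy function times an exponential, $R_t$ is the Airy resolvent kernel, and the integral goes to infinity in one of the directions $1, \omega, \omega^2$. Formulas \eqref{attached} and \eqref{T} are the counterpart for the cusp. The analogy is closest after a Fourier transform, which turns the kernel of $\A$ into a combination of Pearcey-type integrals over half-lines. We will only need the form \eqref{A}.
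\end{remark}

\subsection{The scaling limit}

With $b$ and $d$ from Assumption \ref{ass} we put
\begin{equation} \label{constants}
 c = \frac{2b}{3\sqrt3}, \qquad \lambda = \Big( \frac{\sqrt3\, \pi d}{4}\, N \Big)^{3/8}, \qquad \Lambda = (c\lambda)^{2/3}.
\end{equation}
We let $n, N \to \infty$ in such a way that
\begin{equation} \label{scaling}
 \frac{\frac12 (n-N) - cN(a_N - a)}{\Lambda} \to \tau_1, \qquad
 -\frac{\frac1{12}(n-N) + \frac13 cN(a_N - a)}{\Lambda^2} \to \tau_2.
\end{equation}
Every $(\tau_1, \tau_2) \in \R^2$ can be obtained, and $n = N$, $a_N = a$ gives $\tau_1 = \tau_2 = 0$. Note that \eqref{scaling} forces $n/N - 1$ and $a_N - a$ to be $O(N^{-1/2})$.

\begin{theorem} \label{theo:limit}
The kernels $\K_{\pm 1/2}$ extend to entire functions of two variables. Under Assumption \ref{ass} and the scaling \eqref{scaling}, there are real numbers $\gamma_N$ such that
\begin{equation} \label{limit}
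 \frac{e^{\gamma_N (x^2 - y^2)}}{\lambda}\, K_n\Big( \frac x\lambda, \frac y\lambda \Big) \to
 \K(x,y) := \K_{-1/2}(x^2, y^2) + xy\, \K_{1/2}(x^2, y^2),
\end{equation}
uniformly for $x, y$ in compact subsets of $\C$.
\end{theorem}

The factor $e^{\gamma_N(x^2 - y^2)}$ drops out of all determinants. Hence the correlation functions of the eigenvalues of $\lambda M$ converge locally uniformly to those of the determinantal point process with kernel $\K$, which depends on $\tau_1$ and $\tau_2$ only.

For the quartic model we have $\lambda = 3^{1/4}(N/8)^{3/8}$ and $\Lambda = (N/8)^{1/4}$. After a rescaling of $M$, varying $n/N$ amounts to varying the quadratic coefficient of $V$. So the theorem covers the approach to the multicritical point in both parameters of the phase diagram of \cite{BDK}.

\section{Proofs of Theorems \ref{theo:solution} and \ref{theo:limit}} \label{sec:proofs}

The symbols $C$ and $c_0$ stand for positive constants that may change from line to line.

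\subsection{A vanishing lemma}

\begin{lemma} \label{lem:vanishing}
For $\sigma = 0$ the cusp RH problem has only the zero solution.
\end{lemma}

\begin{proof}
The problem is invariant under Schwarz reflection of the three functions. We may therefore assume that $u$ and $\tilde u$ are real on $\R$ and that $v(\bar X) = \overline{v(X)}$.

Apply Cauchy's formula to $f$ outside a disk. The jumps \eqref{fjump} are analytic and exponentially small in small sectors around the rays, so the rays can be moved. This gives an asymptotic expansion $f(\zeta) \sim \sum_{m \ge 1} f_m \zeta^{-m}$ that is uniform in all directions.

\emph{Case 1: all $f_m$ vanish.} For $L \in \mathbb N$ and large $\rho$, let $T_L < \infty$ be the supremum of $|\zeta^L f(\zeta)|$ over $\zeta \in i\R$, $|\zeta| \ge 2\rho$. Cauchy's formula for $\zeta^L f$ in $|\zeta| > \rho$ and \eqref{fjump} give
\[ T_L \le C_\rho (2\rho)^L + C\, T_L \int_{2\rho}^\infty e^{-s^4} \frac{ds}{s}, \]
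with $C_\rho$ independent of $L$, and $C$ independent of $L$ and $\rho$. Fix $\rho$ so that the last term is at most $T_L/2$. Then $|f(\zeta)| \le 2C_\rho (2\rho/|\zeta|)^L$ for these $\zeta$. Letting $L \to \infty$ we find $v = 0$, and then $u = \tilde u = 0$ by \eqref{vjump}.

\emph{Case 2: $f(\zeta) = f_m \zeta^{-m}(1 + o(1))$ with $f_m \neq 0$ and $m \ge 1$.} We derive a contradiction from the argument principle. Let $X$ run through the lower half of the circle $|X| = \rho^3$, from $-\rho^3$ to $\rho^3$, and write $\Delta \arg$ for the change of argument along this arc. The point $X$ has one cube root in each of $S_0$, $S_1^+$ and $S_2$, and the three values of $g$ at these roots add up to zero. Since $\beta + 2(1+\nu) = 3$, we obtain from \eqref{attached} and \eqref{difference}
\begin{equation} \label{product}
 u(X) \tilde u(X) v(X) = \text{const} \cdot X^{-1-m} (1 - E_0)(1 - E_2)(1 + o(1)), \qquad \rho \to \infty,
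\end{equation}
with a nonzero constant. Here $E_j = \hat v(\zeta^*)/\hat v(\zeta)$ if the cube root $\zeta \in S_j$ lies in $\Omega_1^-$, and $E_j = 0$ otherwise. In the first case
\[ E_j = (1 + o(1)) (\zeta/\zeta^*)^{\beta+m} e^{g(\zeta) - g(\zeta^*)}. \]

The values of $E_0$ at $X = \rho^3$ and of $E_2$ at $X = -\rho^3$ are $(1+o(1)) e^{i\vartheta_j}$, where
\[ \vartheta_0 = \text{const} - \sqrt3 (\rho^4 - \tau_2 \rho^2 + \tau_1 \rho), \qquad
 \vartheta_2 = \text{const} + \sqrt3 (\rho^4 - \tau_2 \rho^2 - \tau_1 \rho). \]
Each $\vartheta_j$ is within $\pi/4$ of $2\pi\mathbb Z$ for an asymptotic proportion $1/4$ of the radii. We let $\rho \to \infty$ through radii for which this happens for neither of them. If $\zeta$ is at angular distance $\chi \le \pi/6$ from $S_1^-$, then $|E_j| \le (1+o(1)) e^{-c_0 \rho^4 \chi}$ and $\arg E_j = \vartheta_j + O(\rho^4 \chi^2) + o(1)$. It follows that $\re E_j \le 3/4$ along the whole arc for large $\rho$. In particular $u$ and $\tilde u$ have no zeros on the circle. If $\mathcal N$ is their total number of zeros inside, then $\Delta \arg (u \tilde u) = \pi \mathcal N$.

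Let $w$ be equal to $u$ on $(0,\infty)$ and to $\tilde u$ on $(-\infty,0)$. Choose a real polynomial $\Pi$ with simple zeros exactly at the sign changes of $w$ in $(-\rho^3, \rho^3)$, and with $\Pi w \le 0$ on this interval. The origin may be one of the sign changes, so $\deg \Pi \le \mathcal N + 1$. By \eqref{admissible}, for $\rho'$ slightly larger than $\rho^3$,
\begin{equation} \label{G}
 G(X) := \Pi(X) v(X) = \int_{-\rho'}^{\rho'} \frac{\Pi(r) w(r) |r|^\nu}{r - X}\, dr + H(X),
\end{equation}
where $H$ is analytic in $|X| < \rho'$ and real on the real line. The integral has nonnegative imaginary part in the lower half-plane. The boundary values $G_-(\pm\rho^3)$ have arguments $\alpha_\pm \in (0,\pi)$.

At the respective endpoint of the arc we have $1 - E_j = 1 - v_-/v_+ = 1 - e^{2i\alpha_\pm}$, whose argument is $\alpha_\pm - \pi/2$. Thus \eqref{product} yields
\begin{align*}
 \Delta \arg G & = \pi \deg \Pi - \pi \mathcal N - \pi(1+m) + \alpha_+ - \alpha_- + o(1) \\
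 & \le -\pi m + \alpha_+ - \alpha_- + o(1).
\end{align*}
Take a small $\epsilon > 0$ and close the arc by a horizontal chord just below the real line. If the chord is close enough to $\R$, then $\im (G + i\epsilon) > 0$ on it, by \eqref{G}. The argument of $G + i\epsilon$ therefore changes along the chord by an amount that is arbitrarily close to $\alpha_- - \alpha_+$. The total change along the closed, positively oriented contour is then negative, which is impossible for an analytic function.
\end{proof}

\subsection{From the integral equation to the RH problem}

\begin{lemma} \label{lem:construction}
Let $\varphi$ be a polynomial, or $\varphi = \varphi_Y$ with $Y > 0$. Suppose $Q - \varphi(i\,\cdot) \in L^2(\R)$ and $Q = \varphi(i\,\cdot) + \A Q$. Then
\[ f(\zeta) = \varphi(\zeta) + \int_\R A(\zeta,s) Q(s)\, ds \]
is attached to an admissible triple, with $\sigma = 0$ in the first case and with pole $1/(X-Y)$ in the second. Moreover $f(\zeta) = \varphi(\zeta) + O(1/\zeta)$ as $\zeta \to \infty$.
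\end{lemma}

\begin{proof}
We have $f(is) = Q(s)$. In closed sectors that avoid the four rays, $f - \varphi$ is analytic, and by the Cauchy-Schwarz inequality it is $O(|\zeta|^{-1/2})$ at $0$ and $O(1/\zeta)$ at infinity. So $Q$ continues analytically to sectors around the two real half-lines, and the integration rays can be rotated slightly. This extends both bounds to all directions. By \eqref{A}, the integral is a sum of Cauchy integrals over the four rays whose densities are the right-hand sides of \eqref{fjump}. Hence $f$ has the jumps \eqref{fjump}.

Define $\hat v$ in $\Omega_1^\pm$, $u(\zeta^3)$ in $\Omega_0$ and $\tilde u(\zeta^3)$ in $\Omega_2$ by \eqref{attached}, and put $v(\zeta^3) = \hat v(\zeta)$ in $S_1^\pm$. Because of \eqref{fjump}, formula \eqref{difference} continues $u(\zeta^3)$ to the closure of $S_0$. On both boundary rays of $S_0$ it gives the same value $(v_+ - v_-)(X)/(2\pi i X^\nu)$. If $\varphi = \varphi_Y$, then $v_+$ and $v_-$ both have principal part $1/(X-Y)$ at $Y$, and the poles cancel. Thus $u$ is analytic in $\C \setminus \{0\}$. The same holds for $\tilde u$, and \eqref{vjump} is satisfied.

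As $X \to 0$, the bound on $f$ gives
\[ u, \tilde u = O(|X|^{-1/2 - \nu/3}) = O(|X|^{-2/3}), \qquad v = O(|X|^{-1/6 - \beta/3}) = O(|X|^{-5/6}). \]
So $u$ and $\tilde u$ are entire. The function \eqref{admissible} has no jump and is $O(|X|^{-5/6})$, so its singularity at $0$ is removable.
\end{proof}

\subsection{Proofs of Proposition \ref{prop:invertible} and Theorem \ref{theo:solution}}

\begin{proof}[Proof of Proposition \ref{prop:invertible}]
Let $\A_0$ be the operator that results from replacing the exponentials in \eqref{A} by $1$. For $\beta = 2$ its kernel is
\[ -\frac{\sqrt3}{2\pi}\, \frac{|s|}{s^2 + ss' + s'^2}. \]
For $\beta = 0$ it is the adjoint of this operator, conjugated by $\sgn s$, so it suffices to study $\beta = 2$. We use
\[ \int_0^\infty \frac{s^z\, ds}{s^2 + 2s\cos\vartheta + 1} = \frac{\pi \sin z\vartheta}{\sin \pi z\, \sin\vartheta}, \qquad \re z = \tfrac12, \]
with $\vartheta = \pi/3$ and $2\pi/3$. It shows that the Mellin transform turns $\A_0$ into multiplication by
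\[ -\frac{1}{2\cos(\pi z/3) - 1} \ \text{ on even functions}, \qquad \frac{1}{2\cos(\pi z/3) + 1} \ \text{ on odd functions}. \]
Since $\re\, 2\cos(\pi z/3) \ge \sqrt3$, both multipliers are bounded and have real part at most $1/(1+\sqrt3)$. With $\chi$ the indicator function of $[-1,1]$, it follows that $I - \chi \A_0 \chi$ is coercive, and hence invertible.

The exponentials in \eqref{A} are $1 + O(s)$ at $0$ and decay rapidly at infinity, while $|i\omega^j s - is'| \ge c_0(|s| + |s'|)$. Therefore $\A - \chi \A_0 \chi$ is a Hilbert-Schmidt operator, and $I - \A$ is Fredholm of index zero. If $Q = \A Q$, then Lemma \ref{lem:construction} with $\varphi = 0$ gives a solution of the cusp RH problem with $\sigma = 0$. By Lemma \ref{lem:vanishing} it vanishes, and so $Q = 0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theo:solution}]
Existence and the formulas follow from Lemma \ref{lem:construction} with $Q = Q_\varphi$. The difference of two solutions is zero by Lemma \ref{lem:vanishing}.
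\end{proof}

\subsection{The phase function} \label{subsec:phase}

We now turn to Theorem \ref{theo:limit}. We work in the variable $X = x^2$, and uniformize by
\begin{equation} \label{curve}
 X(p) = \frac{c^2 p^3}{(p-1)^2}, \qquad x(p) = \frac{c\, p^{3/2}}{p-1}.
\end{equation}
For the moment $c > 0$ is a free parameter and $b = 3\sqrt3\, c/2$. The map $X$ has degree three, and its critical points are $0$, $1$, $3$, with values $0$, $\infty$, $b^2$. Two conjugate arcs over $(0,b^2)$ form a closed curve $\gamma$ through $0$ and $3$. Two conjugate arcs over $(-\infty,0)$ form a closed curve through $0$ and $1$ inside $\gamma$. These curves do not depend on $c$. They divide the plane into the exterior $D_0$, a middle region $D_1$, and an inner region $D_2 \supset (0,1)$. The map $X$ sends these conformally onto the complements of $[0,b^2]$, $(-\infty,b^2]$ and $(-\infty,0]$, respectively.

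Let $D$ be the interior of $\gamma$. Then $x$ maps $D$ conformally onto $\overline\C \setminus [0,b]$, with $\re x > 0$ in $D_1$ and $\re x < 0$ in $D_2$. Near $p = 0$ we have the local coordinate
\[ z = c^{2/3} p\, (1-p)^{-2/3}, \qquad z^3 = X, \]
in which $D_0$, $D_1$, $D_2$ become $S_0$, $S_1^\pm$, $S_2$.

Write $V(x) = W(x^2)$. Since $W(X(p))$ is analytic near $\gamma$, it splits as $W_{\rm in}(p) + W_{\rm out}(p)$, with $W_{\rm in}$ analytic near $\overline D$, $W_{\rm out}$ analytic near $\overline{D_0}$, and $W_{\rm out}(\infty) = 0$. The splitting also defines $W_{\rm in}$ on $(3,\infty)$. With $t = n/N$ we put
\begin{equation} \label{h}
 h(p) = W_{\rm in}(p) + \frac{a_N c}{p-1} - \frac t2 \log(p-1).
\end{equation}
Note that $e^{Nh}$ is single-valued, because $Nt/2 = k$.

We use a contour $\Sigma = \Gamma \cup \widetilde\Gamma \cup (1,3)$ that does not depend on $N$.
\begin{itemize}
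\item $\Gamma$ consists of two conjugate arcs in $D_0$ from $0$ to $3$, close to $\gamma$. They satisfy $\arg X = \pm\pi/3$ near $0$ and $\arg(X - b^2) = \pm 2\pi/3$ near $3$.
\item $\widetilde\Gamma$ consists of the two arcs in $D_2$ from $0$ to $1$ on which $\arg(-x) = \pm\pi/3$.
\end{itemize}
Near $0$ these are the four rays of section \ref{subsec:RH} with $\eta = \pi/9$. For $p \in D_0 \cup D_2$ we let $p^*$ be the point of $D_1$ with the same $X$, and for $p \in (1,3)$ we let $p^* \in (3,\infty)$ be the point with the same $X$. The contours $\Sigma$ and $\Sigma^* = \{p^* : p \in \Sigma\}$ meet only at $0$, $1$ and $3$, and at nonzero angles.

\begin{lemma} \label{lem:phase}
For $(t, a_N)$ near $(1,a)$ one can choose the parameter $c$ in \eqref{curve} and \eqref{h}, depending analytically on $(t,a_N)$ and equal to \eqref{constants} at $(1,a)$, such that the following hold.
\begin{enumerate}
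\item[\rm (a)] Near $p = 0$ we have $h = \text{\rm const} + \sum_{j \ge 1} h_j z^j$ with real $h_j$. Up to errors that are quadratic in $(t-1, a_N - a)$,
\[ c^{2/3} h_1 = \tfrac12 (t-1) - c(a_N - a), \qquad c^{4/3} h_2 = -\tfrac1{12}(t-1) - \tfrac13 c (a_N - a). \]
At $(1,a)$ we have $h_4 = \sqrt3\, \pi d/4$.
\item[\rm (b)] For $p \in D_0$ near $3$, the function $\phi = h(p) - h(p^*)$ equals $(X-b^2)^{3/2}$ times a real analytic function of $X$, which is positive at $b^2$.
\item[\rm (c)] $\Gamma$ can be chosen so that, outside any fixed neighborhoods of $0$ and $3$,
\[ \re \big( h(p) - h(p^*) \big) \le -c_0 (1 + |x(p)|), \qquad p \in \Sigma, \]
for all $(t,a_N)$ close enough to $(1,a)$.
\end{enumerate}
\end{lemma}

The proof is in section \ref{sec:appendix}. From now on $c$ in \eqref{curve} and \eqref{h} is chosen as in the lemma, and $\lambda$ remains as in \eqref{constants}. We introduce the rescaled variables and scales
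\[ \zeta = \lambda^{2/3} z, \quad \delta_0 = N^{-1/4}, \qquad Z = \big( \tfrac34 N \phi \big)^{2/3}, \quad \delta_1 = N^{-1/3}. \]
Thus $|p| \asymp \delta_0 |\zeta|$ near $0$, and $|p-3| \asymp \delta_1 |Z|^{1/2}$ near $3$. By part (a) and \eqref{scaling},
\begin{equation} \label{gN}
 Nh = \text{const} + \gamma_N \zeta^3 + g_N(\zeta), \qquad \gamma_N = N h_3/\lambda^2,
\end{equation}
where $g_N \to g$ uniformly on compact sets.

\subsection{Transformation to a scalar problem}

Since $V$ is even, $\mathcal K_n(-x,-y) = \mathcal K_n(x,y)$, and we can write
\[ \mathcal K_n(x,y) = \sum_{\varepsilon = 0}^1 (xy)^\varepsilon\, \mathcal K_{n,\varepsilon}(x^2, y^2). \]
Fix $\varepsilon$ and put $\nu = \varepsilon - \frac12$. Let $Y_n \to Y$ be a convergent sequence in $\C$, and let $y^2 = Y_n/\lambda^2$. Then $P(X) = \mathcal K_{n,\varepsilon}(X, y^2)$ is a polynomial of degree $< k$. Define
\begin{multline} \label{Cauchy}
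 \mathcal C(x) = \int_\R \frac{r^\varepsilon P(r^2)\, e^{-NV(r) + Na_N(r-x)}}{r - x}\, dr \\
 + \frac{1}{2y^\varepsilon} \left( \frac{e^{Na_N(y-x)}}{x-y} + (-1)^\varepsilon \frac{e^{-Na_N(y+x)}}{x+y} \right),
\end{multline}
with the limiting value if $y = 0$. By \eqref{reproducing} with $q(r) = r^j e^{Na_N r}$, $j < k$, the first $k$ terms in the expansion of $e^{Na_N x} \mathcal C(x)$ at infinity cancel. Hence, for fixed $n$,
\begin{equation} \label{Cbound}
 e^{Na_N x}\, \mathcal C(x) = O\big( |x|^{-k}/|\im x| \big), \qquad x \to \infty.
\end{equation}

Combining the contributions of $r$ and $-r$ in \eqref{Cauchy}, we get for $|x|^2 < \rho$ and $\rho > |y|^2$,
\[ \mathcal C(x) = x^{1-\varepsilon} \left( \int_0^\rho \frac{P(r) e^{-NW(r)} r^\nu}{r - x^2}\, dr + \frac{1}{x^2 - y^2} \right) + \text{analytic function of } x. \]
Put $v(X) = x^{\varepsilon-1} \mathcal C(x)$ with $x = X^{1/2}$. We split the analytic term into its even and odd parts. After multiplication by $x^{\varepsilon-1}$, one part is analytic in $X$, and the other is $X^\nu$ times an analytic function. The latter equals a Cauchy integral over $(-\rho,0)$ as in \eqref{admissible}, plus an analytic function. So $v$ satisfies \eqref{admissible} with $u = Pe^{-NW}$, with some entire $\tilde u$, and with pole $1/(X - y^2)$.

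Condition \eqref{admissible} is preserved if all three functions are multiplied by an entire function that equals $1$ at the pole. It follows that
\begin{equation} \label{rescaled}
\begin{aligned}
 u_n(X) & = \lambda^{-2\nu-2} e^{\gamma_N(X - Y_n)} (Pe^{-NW})(X/\lambda^2), \\
 v_n(X) & = \lambda^{-2} e^{\gamma_N(X-Y_n)} v(X/\lambda^2),
\end{aligned}
\end{equation}
and the similarly rescaled $\tilde u_n$ are admissible with pole $1/(X - Y_n)$, in disks that exhaust $\C$. The left-hand side of \eqref{limit} is the sum over $\varepsilon$ of $(xy)^\varepsilon u_n(x^2)$, where $x, y$ now denote the rescaled variables and $Y_n = y^2$. It is therefore enough to prove the following statement.
\begin{itemize}
\item[$(*)$] The cusp RH problem with pole $1/(X-Y)$ has a solution $(u, \tilde u, v)$, and $u_n \to u$ uniformly on compact sets.
\end{itemize}
Indeed, the solution is unique by Lemma \ref{lem:vanishing}, and the sequence $Y_n \to Y$ is arbitrary. So $(*)$ gives locally uniform convergence in both variables, and the limit is entire.

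Let $\mathbf v(p) = x(p)^{\varepsilon-1} \mathcal C(x(p))$ for $p \in D$, continued analytically through $\gamma$ up to $\Gamma$. With
\[ B(p) = p^\beta (3-p)^{1/2} (p-1)^{\varepsilon-2} \]
and a constant $\kappa_n \neq 0$, we define
\begin{equation} \label{fn}
 f_n(p) = \kappa_n B(p) e^{Nh(p)} \times \begin{cases}
 \mathbf v(p), & \text{between } \widetilde\Gamma \text{ and } \Gamma, \\
 \mathbf v(p) - \mathbf v(p^*), & \text{inside } \widetilde\Gamma \text{ and outside } \Gamma. \end{cases}
\end{equation}
Inside $\widetilde\Gamma$ the difference is $X^\nu$ times an entire function of $X$, so $f_n$ has no jump on $(0,1)$. Just outside $\Gamma$ the difference is $\mp 2\pi i\, x^{2\nu} P e^{-NW}$ for $\pm \im p > 0$. In both half-planes this gives
\[ f_n(p) = -2\pi \kappa_n c^{2\nu}\, \frac{p^{\varepsilon+1/2} (p-3)^{1/2}}{(p-1)^{k+\varepsilon+1}}\, P(X(p))\, e^{N(a_N c/(p-1) - W_{\rm out}(p))}, \]
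and this is how \eqref{fn} is to be read in the whole exterior of $\Gamma$. Thus $f_n$ is analytic there, and $f_n(p) = O(1/p)$ at infinity since $\deg P < k$.

Apart from poles at $|\zeta|^3 = |Y_n|$, the function $f_n$ is analytic off $\Sigma$. On all of $\Sigma$ the jump has the form
\begin{equation} \label{fnjump}
 (f_{n,+} - f_{n,-})(p) = J(p) f_n(p^*), \qquad |J(p)| = \left| \frac{B(p)}{B(p^*)}\, e^{N(h(p) - h(p^*))} \right|.
\end{equation}
We fix $\kappa_n$ so that near $p = 0$,
\begin{equation} \label{local0}
 f_n(p) = \delta_0^{-1/2} (1 + O(p))\, e^{g_N(\zeta) - g(\zeta)}\, \mathsf f_n(\zeta),
\end{equation}
where $\mathsf f_n$ is attached to $(u_n, \tilde u_n, v_n)$ with $\eta = \pi/9$. This is possible by \eqref{gN} and \eqref{rescaled}.

The point $p = 1$ does not contribute to Cauchy's formula for $f_n$. To see this, note that $f_n(p) = O(|p-1|/|\im p|)$ near $1$ by \eqref{Cbound}. The jumps decay faster than any power of $p - 1$, and their Cauchy integrals satisfy the same bound. The difference $\sum_j b_j (p-1)^j$ has an isolated singularity at $1$. On the circle $|p-1| = \rho$, its product with $1 - \rho^2/(p-1)^2$ is bounded independently of $\rho$. Hence $b_j - \rho^2 b_{j+2} = O(\rho^{-j})$ as $\rho \to 0$, and so $b_j = 0$ for $j < 0$.

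\subsection{An a priori estimate}

Let $U(\rho)$ be the union of the neighborhood $|\zeta| < \rho$ of $0$ and the neighborhood $|Z| < \rho$ of $3$. It is invariant under $p \mapsto p^*$. We put
\[ w(p) = \frac{\delta_0^{1/2}}{|p|} + \frac{\delta_1^{1/2}}{|p-3|}, \qquad
 M_n = \sup_{U(2\rho) \setminus U(\rho)} \frac{|f_n|}{w}. \]

\begin{lemma} \label{lem:apriori}
Fix $\rho$ sufficiently large. Then, for all large $n$, we have $|f_n(p)| \le C M_n w(p)$ for all $p \notin U(\rho)$ in fixed neighborhoods of $0$ and $3$. The constant $C$ does not depend on $n$.
\end{lemma}

\begin{proof}
We take $\rho$ so large that the poles of $f_n$ are in $U(\rho/2)$. Let $q \in \Sigma \setminus U(\rho)$. By Lemma \ref{lem:phase} and \eqref{scaling}, for $\rho$ and $n$ large,
\begin{equation} \label{Jbound}
 |J(q)| \le C \begin{cases}
 e^{-c_0 (|q|/\delta_0)^4} & \text{near } 0, \\
 e^{-c_0 (|q-3|/\delta_1)^3} & \text{near } 3, \\
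 e^{-c_0 N} |q-1| & \text{elsewhere}, \end{cases}
\end{equation}
with constants independent of $\rho$. Here ``near'' refers to fixed small disks, and the first two bounds also hold in small sectors around $\Sigma$.

For $p \notin U(2\rho)$, Cauchy's formula reads
\begin{equation} \label{fnCauchy}
 f_n(p) = -\frac{1}{2\pi i} \oint_{\partial U(\rho)} \frac{f_n(q)}{q-p}\, dq + \frac{1}{2\pi i} \int_{\Sigma \setminus U(\rho)} \frac{J(q) f_n(q^*)}{q-p}\, dq.
\end{equation}
Let $T$ be the supremum of $|f_n|/w$ on $\Sigma^* \setminus U(2\rho)$. It is finite, by the behavior of $f_n$ at $1$ and at infinity. For $p \in \Sigma^*$ and $q \in \Sigma$ we have
\[ |q-p| \ge c_0 |p|, \qquad |q-p| \ge c_0 |p-3|, \qquad |q-p| \ge c_0 |q-1| (1+|p|) \]
in the three cases of \eqref{Jbound}, respectively. In the first two cases $w(q^*) \le Cw(q)$, and in the third $w(q^*) \le C$.

Let $p \in \Sigma^* \setminus U(2\rho)$. The first integral in \eqref{fnCauchy} and the part of the second that lies in $U(2\rho)$ are at most $C_\rho M_n w(p)$. The remaining part near $0$ is at most
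\[ \frac{CT}{|p|} \int_{c_0 \rho \delta_0}^\infty e^{-c_0 (r/\delta_0)^4} \Big( \frac{\delta_0^{1/2}}{r} + \delta_1^{1/2} \Big) dr
 \le C T e^{-c_0 \rho}\, \frac{\delta_0^{1/2}}{|p|}. \]
In the same way, the remaining part near $3$ is at most $CTe^{-c_0\rho} \delta_1^{1/2}/|p-3|$. The rest is at most $CTe^{-c_0 N}/(1+|p|)$. Altogether $T \le C_\rho M_n + T/2$ for large $\rho$ and $n$, and so $T \le 2C_\rho M_n$.

With this bound, the same estimates of \eqref{fnCauchy} prove the lemma for $p$ outside arbitrarily small sectors around $\Sigma$. Suppose finally that $p \notin U(2\rho)$ is in such a sector at $0$. We push the contour away from $p$ inside a disk of radius $c_0 |p|$. For $q$ in that disk, $J(q)$ is bounded and $q^*$ is in the region already treated. The new piece of the contour therefore contributes at most $CM_n w(p)$. The point $3$ is handled in the same way.
\end{proof}

\subsection{Proof of Theorem \ref{theo:limit}}

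\begin{proof}
We prove $(*)$. Divide all functions by $1 + M_n$, and pass to a subsequence along which $1/(1+M_n) \to \sigma \in [0,1]$.

\emph{The cusp.} On compact subsets of $|\zeta| \ge \rho$ we have $w \asymp \delta_0^{-1/2}/|\zeta|$ for large $n$, with constants independent of the subset. Lemma \ref{lem:apriori} and \eqref{local0} then give $|\mathsf f_n(\zeta)|/(1+M_n) \le C/|\zeta|$ on each such subset, for large $n$ and with a fixed $C$. By \eqref{attached} and \eqref{difference}, the normalized $u_n$, $\tilde u_n$, $v_n$ are bounded on every large circle. By the maximum principle, $u_n$, $\tilde u_n$ and the analytic functions \eqref{admissible} are, after normalization, bounded on every disk.

Montel's theorem now gives a further subsequence that converges to an admissible triple with pole $\sigma/(X-Y)$. The attached functions converge uniformly on annuli in $|\zeta| \ge \rho$, and their limit is $O(1/\zeta)$. So the limit triple solves the cusp RH problem with pole $\sigma/(X-Y)$.

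\emph{The soft edge.} Near $X = b^2$ the mean $h_e = \frac12 (h(p) + h(p^*))$ is analytic in $X$, and $Z$ is a real conformal function of $X$. Regard
\[ u_n^e = \kappa_n' e^{Nh_e} X^\nu P e^{-NW}, \qquad v_n^e = \kappa_n' e^{Nh_e} v \]
as functions of $Z$. Then $u_n^e$ is analytic and $v^e_{n,+} - v^e_{n,-} = 2\pi i\, u_n^e$ on the real line. By \eqref{fn} we can choose the constant $\kappa_n'$ so that
\[ |f_n| \asymp \delta_1^{-1/2} |Z|^{1/4} \times \begin{cases}
 \big| e^{-\frac23 Z^{3/2}} v_n^e(Z) \big| & \text{in } D_1, \\
 \big| e^{\frac23 Z^{3/2}} u_n^e(Z) \big| & \text{outside } \Gamma. \end{cases} \]
Between $\gamma$ and $\Gamma$, \eqref{fn} expresses $u_n^e$ through $f_n(p)$ and $f_n(p^*)$, and there $\re Z^{3/2} \le 0$ near $3$. Moreover $w \asymp \delta_1^{-1/2} |Z|^{-1/2}$ on compact subsets of $|Z| \ge \rho$.

As before, a subsequence of the normalized pairs converges to a pair $(u^e, v^e)$. Here $u^e$ is entire, $v^e_+ - v^e_- = 2\pi i\, u^e$ on $\R$, and
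\[ u^e(Z) = O\big( Z^{-3/4} e^{-\frac23 Z^{3/2}} \big), \qquad v^e(Z) = O\big( Z^{-3/4} e^{\frac23 Z^{3/2}} \big), \qquad Z \to \infty. \]
The function $v^e(Z) \overline{u^e(\bar Z)}$ is $O(Z^{-3/2})$ and has the jump $2\pi i |u^e|^2$ on $\R$. Cauchy's theorem in the two half-planes gives $\int_\R |u^e|^2 = 0$, so $u^e = 0$. Then $v^e \Ai$ is entire and $O(1/Z)$, so $v^e = 0$ as well. Consequently $|f_n|/((1+M_n) w) \to 0$ uniformly on $\rho \le |Z| \le 2\rho$.

\emph{Conclusion.} Suppose $\sigma = 0$. By Lemma \ref{lem:vanishing} the limit at the cusp is also zero. Then $M_n/(1+M_n) \to 0$ by the definition of $M_n$, which contradicts $1/(1+M_n) \to 0$. Hence $\sigma > 0$.

Dividing the limit triple by $\sigma$, we see that the cusp RH problem with pole $1/(X-Y)$ is solvable, and that $u_n$ converges along the subsequence to the first component of the solution. The solution is unique, and the argument applies to every subsequence. This proves $(*)$. For $Y > 0$ the limit is $\K_\nu(\cdot,Y)$, by Theorem \ref{theo:solution}.
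\end{proof}

\section{The correlation kernel} \label{sec:kernel}

\subsection{The one-point function}

The following asymptotics distinguish $\K$ from the Pearcey, Painlev\'e II, tacnode and Duits-Geudens kernels, whose densities grow with the exponents $\frac13$, $2$, $\frac12$ and $\frac12$.

\begin{proposition}
As $x \to \pm\infty$,
\[ \K(x,x) = \frac{1}{\sqrt3\, \pi} \Big( 4|x|^{5/3} - 2\tau_2 |x|^{1/3} + \tau_1 |x|^{-1/3} \Big) + O(1/|x|). \]
\end{proposition}

\begin{proof}
Let $\Theta(X) = \im g(\omega X^{1/3}) = \frac{\sqrt3}{2} (X^{4/3} - \tau_2 X^{2/3} + \tau_1 X^{1/3})$. In \eqref{Knu} we write $R_\nu(\zeta,\xi)$ as $1/(\zeta - \xi)$ plus the integral from \eqref{T}. As $Y \to X$, the two terms $1/(\zeta_j - \xi_j)$ together contribute $X^{-\nu} \Theta'(X)/\pi$.

For $Y = X$ all exponentials in \eqref{Knu} have modulus one. The terms $1/(\zeta_j - \xi_l)$ with $j \ne l$ are $O(X^{-1/3})$. The integrals are $O(X^{-1/2})$, since $A(\zeta_j, \cdot)$ has $L^2$ norm $O(X^{-1/3})$ and $1/(i\,\cdot - \xi_l)$ has $L^2$ norm $O(X^{-1/6})$. Hence $X^\nu \K_\nu(X,X) = \Theta'(X)/\pi + O(1/X)$. Now insert this in \eqref{limit}.
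\end{proof}

\subsection{Integrable form}

Let $u^{(j)}$ be the first component of the triple in Theorem \ref{theo:solution}\,(a) for $\varphi(\zeta) = \zeta^j$. For $Y > 0$ let $\mathcal T \varphi_Y(\zeta) \sim \sum_{m \ge 1} f_m(Y) \zeta^{-m}$ be the expansion at infinity.

\begin{proposition}
For $Y > 0$ we have
\begin{align}
 \K_\nu(X,Y) & = \frac{u^{(2)}(X) f_1(Y) + u^{(1)}(X) f_2(Y) + u^{(0)}(X) f_3(Y)}{X-Y}, \label{CD} \\
 \frac{\partial}{\partial \tau_1} \K_\nu(X,Y) & = -u^{(0)}(X) f_1(Y). \label{rankone}
\end{align}
\end{proposition}

\begin{proof}
Multiply the solution in Theorem \ref{theo:solution}\,(b) by $X - Y$. The result is admissible with $\sigma = 0$, and its attached function is $f_1 \zeta^2 + f_2 \zeta + f_3 + O(1/\zeta)$. Part (a) of the theorem gives \eqref{CD}.

The operator $\A$ is analytic in $\tau_1$, so $I - \A$ remains invertible for complex $\tau_1$ near a real value. Lemma \ref{lem:construction} holds for such $\tau_1$ with locally uniform bounds, and hence $\partial f/\partial \tau_1 = O(1/\zeta)$ for $f = \mathcal T \varphi_Y$. The $\tau_1$-derivative of the triple is admissible with $\sigma = 0$. Its attached function is $\partial f/\partial\tau_1 - \zeta f = -f_1 + O(1/\zeta)$, and \eqref{rankone} follows.
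\end{proof}

Thus $\partial \K/\partial \tau_1$ has rank at most two, in analogy with the formula for the Duits-Geudens kernel in \cite{Kui}.

\section{Appendix: Proofs of Lemma \ref{lem:phase} and Proposition \ref{prop:quartic}} \label{sec:appendix}

\begin{proof}[Proof of Lemma \ref{lem:phase}]
We begin with $(t,a_N) = (1,a)$ and $c$ as in \eqref{constants}. The functions
\begin{align*}
 G_0(p) & = \int_0^b \log(X(p) - y^2)\, d\mu(y) - \tfrac12 \log\big( c^2(p-1) \big) + \frac{ac}{p-1}, \\
 G_1(p) & = \int_0^b \log(x(p) - y)\, d\mu(y) + \tfrac12 \log(p-1) + a x(p) - \frac{ac}{p-1} - \ell + \log c
\end{align*}
are analytic in $D_0$ and $D$, respectively. They are continuous up to $\gamma$, and $G_0(\infty) = 0$. On $\gamma$ the two integrals are boundary values from opposite sides of the cut, so their imaginary parts cancel. By \eqref{EL} we get $G_0 + G_1 = W(X(p))$ on $\gamma$. The splitting is unique, hence $G_0 = W_{\rm out}$ and $G_1 = W_{\rm in}$. This gives
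\begin{equation} \label{hmu}
 h(p) = ax + \int_0^b \log(x-y)\, d\mu(y) + \text{const}, \qquad p \in D, \ x = x(p),
\end{equation}
and for $p \in D_0$ near $\gamma$ or on $(3,\infty)$, with $x = x(p^*)$,
\begin{equation} \label{phimu}
 \phi = V(x) - ax + \ell - \int_{-b}^b \log(x-y)\, d\mu(y) - \int_0^b \log(x-y)\, d\mu(y).
\end{equation}

Taking imaginary parts in \eqref{hmu} on the upper half of $\gamma$, where $z = \omega x^{2/3}$, we find
\[ \pi \mu([0,x]) = \sum_{j \ge 1} h_j \sin(2\pi j/3)\, x^{2j/3}. \]
Since $\psi(x) \sim d x^{5/3}$, it follows that $h_1 = h_2 = 0$ and $h_4 = \sqrt3\, \pi d/4$. In particular $dh/dx \to 0$ as $x \to 0-$, and \eqref{hmu} gives
\begin{equation} \label{sumrule}
 a = \int_0^b \frac{d\mu(y)}{y}.
\end{equation}

By \eqref{phimu}, $\phi_+(x) = -2\pi i \mu([x,b])$ on $(0,b)$, and $\phi > 0$ for $x > b$. Near $p = 3$ the function $\phi$ is odd and analytic in $\varkappa = (X - b^2)^{1/2}$, say $\phi = \phi_1 \varkappa + \phi_3 \varkappa^3 + \cdots$, where $\phi_1$ is a nonzero multiple of $h'(3)$. The square root behavior of $\psi$ gives $\phi_1 = 0$ and $\phi_3 > 0$. These expansions at $0$ and $3$, together with $\psi > 0$ and the Cauchy-Riemann equations, allow us to choose $\Gamma$ with $\re \phi < 0$ away from its endpoints.

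Next let $p \in \widetilde\Gamma$, so that $x(p^*) = -x(p) = re^{\pm i\pi/3}$ with $r > 0$. By \eqref{hmu} and \eqref{sumrule},
\[ \re \big( h(p^*) - h(p) \big) = \int_0^b \Big( \frac ry - \artanh \frac{ry}{r^2+y^2} \Big) d\mu(y). \]
The integrand is positive, because $\artanh q \le q/(1-q^2)$ and
\[ \frac{ry(r^2+y^2)}{r^4 + r^2y^2 + y^4} < \frac ry. \]
The integral is $ar + O(1)$ as $r \to \infty$. Finally, $\phi = V(x) + O(1+x)$ as $x \to +\infty$. This proves (c) at $(1,a)$. The last two asymptotic formulas hold uniformly for nearby parameters, with $a_N$ in place of $a$, and on compact parts of $\Sigma$ we can use continuity. So (c) persists under small changes of $(c,t,a_N)$.

It remains to choose $c$. The derivative with respect to $\log c$ at fixed $X$ is
\[ \mathcal D = c\, \frac{\partial}{\partial c} - \frac{2p(p-1)}{p-3}\, \frac{\partial}{\partial p}. \]
From $\mathcal D W_{\rm in} = -\mathcal D W_{\rm out}$ we see that $\mathcal D W_{\rm in}$ is rational, vanishes at infinity, and has at most a simple pole at $3$. Moreover
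\[ \mathcal D\, \frac{c}{p-1} = \frac{3c}{p-3}, \qquad \mathcal D \big( -\tfrac12 \log(p-1) \big) = 1 + \frac{3}{p-3}. \]
Hence $\mathcal D h = t + \text{const}/(p-3)$. If $h'(3) = 0$, there is no pole, and $\mathcal D h = t$.

At the critical parameters we therefore have $\mathcal D \phi = 0$. Since $\mathcal D \varkappa^2 = -2b^2$, the coefficient of $\varkappa$ in this identity gives $c\, \partial \phi_1/\partial c = 3b^2 \phi_3 \neq 0$. By the implicit function theorem, the equation $\phi_1 = 0$ determines $c$ as an analytic function of $(t,a_N)$. This proves (b).

With this choice $\mathcal D h$ is constant in $p$. So at fixed $z$, and up to additive constants, the total derivatives of $h$ with respect to $t$ and $a_N$ are $-\frac12 \log(1-p)$ and $c/(p-1)$. Put $\hat z = c^{-2/3} z$. Then $p = \hat z - \frac23 \hat z^2 + O(\hat z^3)$, and
\[ -\tfrac12 \log(1-p) = \tfrac12 \hat z - \tfrac1{12} \hat z^2 + O(\hat z^3), \qquad
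 \frac{c}{p-1} = -c - c\hat z - \tfrac13 c \hat z^2 + O(\hat z^3). \]
This gives the formulas for $h_1$ and $h_2$ in (a).
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:quartic}]
Take $c = 3^{-1/4}$ and $t = 1$ in \eqref{h}, so that $ac = \frac13$ and $b = \frac12 3^{5/4}$. The function $W_{\rm in}$ is the polynomial part of $W(X(p))$ at infinity, which is $\frac1{12} p^2 - \frac16 p$ plus a constant. Hence
\[ h'(p) = \frac{p^2(p-3)}{6(p-1)^2}, \qquad \frac{dh}{dx} = \frac{x(p-1)}{\sqrt3}. \]
For $0 < |x| < b$, let $p_+(x)$ be the solution of $X(p) = x^2$ in the upper half-plane, and put
\[ \psi(x) = \frac{|x|\, \im p_+(x)}{\sqrt3\, \pi} > 0. \]
This function vanishes like a square root at $\pm b$. At the origin $\im p_+(x) \sim \frac{\sqrt3}{2} (|x|/c)^{2/3}$, which gives the exponent $5/3$ and the stated value of $d$.

On $D$, the derivative $dh/dx$ is a bounded analytic function of $x \in \C \setminus [0,b]$. By \eqref{h} it equals $a + 1/(2x) + O(x^{-2})$ at infinity. On $D_0$, the function $V'(x) - dh/dx$ is bounded and analytic in $x \in \C \setminus [-b,b]$, and it equals $1/x + O(x^{-3})$ at infinity. Comparing the jumps on the cuts, we find
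\[ \frac{dh}{dx} \Big|_{D} = a + \int_0^b \frac{\psi(y)\, dy}{x-y}, \qquad
 \frac{dh}{dx} \Big|_{D_0} = V'(x) - \int_{-b}^b \frac{\psi(y)\, dy}{x-y}, \]
and $\psi$ has total mass one. The derivative of the left-hand side of \eqref{EL} is therefore $x \re(p_1 - p_0)/\sqrt3$, where $p_j \in \overline{D_j}$ are the points over $x^2$, taken as limits from the same side. For $0 < x < b$ we have $p_1 = \overline{p_0}$, and for $x > b$ we have $p_1 < 3 < p_0$. This proves \eqref{EL}.
\end{proof}

\begin{thebibliography}{99}

\bibitem{ALT} A.I. Aptekarev, V.G. Lysov, and D.N. Tulyakov, Random matrices with external source and the asymptotic behaviour of multiple orthogonal polynomials, Sb. Math. 202 (2011), 155--206.

\bibitem{BLS} J. Baik, K. Liechty, and G. Schehr, On the joint distribution of the maximum and its position of the Airy$_2$ process minus a parabola, J. Math. Phys. 53 (2012), 083303.

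\bibitem{BDK} P. Bleher, S. Delvaux, and A.B.J. Kuijlaars, Random matrix model with external source and a constrained vector equilibrium problem, Comm. Pure Appl. Math. 64 (2011), 116--160.

\bibitem{BK1} P. Bleher and A.B.J. Kuijlaars, Random matrices with external source and multiple orthogonal polynomials, Int. Math. Res. Not. 2004, no. 3, 109--129.

\bibitem{BK3} P. Bleher and A.B.J. Kuijlaars, Large $n$ limit of Gaussian random matrices with external source, part III: double scaling limit, Comm. Math. Phys. 270 (2007), 481--517.

\bibitem{BH} E. Br\'ezin and S. Hikami, Universal singularity at the closure of a gap in a random matrix theory, Phys. Rev. E 57 (1998), 4140--4149.

\bibitem{CK} T. Claeys and A.B.J. Kuijlaars, Universality of the double scaling limit in random matrix models, Comm. Pure Appl. Math. 59 (2006), 1573--1603.

\bibitem{CR} T. Claeys and S. Romano, Biorthogonal ensembles with two-particle interactions, Nonlinearity 27 (2014), 2419--2444.

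\bibitem{CW} T. Claeys and D. Wang, Random matrices with equispaced external source, Comm. Math. Phys. 328 (2014), 1023--1077.

\bibitem{DKMVZ} P. Deift, T. Kriecherbauer, K.T-R McLaughlin, S. Venakides, and X. Zhou, Uniform asymptotics for polynomials orthogonal with respect to varying exponential weights and applications to universality questions in random matrix theory, Comm. Pure Appl. Math. 52 (1999), 1335--1425.

\bibitem{Del} S. Delvaux, The tacnode kernel: equality of Riemann-Hilbert and Airy resolvent formulas, Int. Math. Res. Not. 2018, no. 1, 160--201.

\bibitem{DeK} K. Deschout and A.B.J. Kuijlaars, Critical behavior in Angelesco ensembles, J. Math. Phys. 53 (2012), 123523.

\bibitem{DHL} M. Duits, N. Hayford, and S.-Y. Lee, The Ising model coupled to 2D gravity: critical partition function, arXiv:2606.27125.

\bibitem{EKS} L. Erd\H{o}s, T. Kr\"uger, and D. Schr\"oder, Cusp universality for random matrices I: local law and the complex Hermitian case, Comm. Math. Phys. 378 (2020), 1203--1278.

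\bibitem{Kui} A.B.J. Kuijlaars, The tacnode Riemann-Hilbert problem, Constr. Approx. 39 (2014), 197--222.

\bibitem{MFS} A. Mart\'inez-Finkelshtein and G.L.F. Silva, Spectral curves, variational problems and the Hermitian matrix model with external source, Comm. Math. Phys. 383 (2021), 2163--2242.

\bibitem{TW} C.A. Tracy and H. Widom, The Pearcey process, Comm. Math. Phys. 263 (2006), 381--400.

\bibitem{Wang} D. Wang, Hard edge universality of Muttalib-Borodin ensembles with real parameter $\theta$, arXiv:2312.14840.

\bibitem{WX} D. Wang and S.-X. Xu, Hard to soft edge transition for the Muttalib-Borodin ensembles with integer parameter $\theta$, arXiv:2501.16746.

\bibitem{ZJ} P. Zinn-Justin, Random Hermitian matrices in an external field, Nuclear Phys. B 497 (1997), 725--732.

\end{thebibliography}

\end{document}
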